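\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Mp}{\mathcal M_p}
\newcommand{\E}[1]{\mathbb E\left[#1\right]}
\newcommand{\Prob}[1]{\mathbb P\left(#1\right)}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\convdist}{\overset{d}{\to}}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Interacting and degree-constrained spanning trees\\ in high dimensions are Brownian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
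\maketitle

\begin{abstract}
We consider a random spanning tree of the torus $\Z_L^d$, $d\ge5$, which is constrained to have maximum degree at most $k\ge3$ and is weighted by an arbitrary finite-range interaction, of any strength. We prove that its distances are of order $L^{d/2}$ and that, on rescaling, it converges to the Brownian continuum random tree in the Gromov--Hausdorff--Prokhorov sense. The scale factor is allowed to be random, and we show that it is deterministic in the absence of phase coexistence. The result covers, for example, the uniform spanning tree of maximum degree three.

These models are not determinantal. We represent each of them as a mixture of weighted spanning trees of random subnetworks, and control the isoperimetry of the subnetworks by a sprinkling argument carried out inside the Cauchy--Binet formula. We then show that a single spectral moment of a network suffices for convergence to the Brownian tree.
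\end{abstract}

\section{Introduction}

\subsection{Trees with local weights}

Give each labelled tree $t$ on $n$ vertices the weight $\prod_v w(\deg_t(v))$. Apart from the role of the root, the resulting random tree is a size-conditioned Bienaym\'e tree with offspring weights $w(j+1)/j!$. If the offspring distribution is critical with finite positive variance, then the scaling limit is the Brownian continuum random tree (Aldous~\cite{A1,A3}). If it is critical and attracted to a stable law, then the limit is a stable tree (Duquesne~\cite{Duq}). Goldschmidt and Hill~\cite{GH} have recently given a new proof of the latter theorem, in which a Pr\"ufer code is used to grow the tree one branch at a time. All of these arguments rely on the fact that any vertex may be joined to any other.

In this paper, we ask what remains of this universality when the tree is required to span a lattice. If $w$ is constant, we obtain the uniform spanning tree. Wilson's algorithm then takes the place of the Pr\"ufer code, and above four dimensions the limit is again Brownian~\cite{PR,ANS}. For other weights, neither tool applies directly.

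Let $(V,E)$ be the nearest-neighbour torus $\Z_L^d$, and write $n=L^d$. Fix an integer $k$, a range $\rho\ge1$ and a strength $\beta\ge0$. For $x\in V$, let $E_x$ be the set of edges of the box $x+[-\rho,\rho]^d$, and let $\Phi_x$ be any function from the subsets of $E_x$ to $[-\beta,\beta]$. Let $T_L$ be a random spanning tree with law
\begin{equation}\label{eq:model}
\Prob{T_L=t}\ \propto\ \Ind\Big(\max_{x}\deg_t(x)\le k\Big)\exp\Big(-\sum_{x\in V}\Phi_x(t\cap E_x)\Big).
\end{equation}
The constraint is vacuous if $k\ge2d$, and a Hamiltonian path satisfies it if $k\ge2$. The family (\ref{eq:model}) includes the weights $\prod_vw(\deg_t(v))$ whenever $w$ is positive on $\{1,\dots,k\}$ and zero beyond.

Write $d_L$ for the graph distance in $T_L$ and $\mu_L$ for the uniform probability measure on $V$. Let $(\Tcal,d_\Tcal,\mu)$ be the Brownian continuum random tree, normalised to be the limit of the uniform labelled tree on $n$ vertices with distances divided by $\sqrt n$. Our main result is the following.

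\begin{theorem}\label{thm:main}
Let $d\ge5$ and $k\ge3$, and let $\rho$ and $\beta$ be arbitrary. There exist positive random variables $\sigma_L$, defined jointly with $T_L$, such that $(\log\sigma_L)$ is tight and
\[
\Big(V,\frac{d_L}{\sigma_L\sqrt n},\mu_L\Big)\convdist(\Tcal,d_\Tcal,\mu)
\]
as $L\to\infty$, in the Gromov--Hausdorff--Prokhorov sense. Moreover, along any subsequence for which $\sigma_L\convdist\sigma$, we have $(V,n^{-1/2}d_L,\mu_L)\convdist(\Tcal,\sigma d_\Tcal,\mu)$ with $\sigma$ independent of $\Tcal$.
\end{theorem}

In particular, the diameter of $T_L$ is of order $\sqrt n$ in probability. Scale-free statistics, such as the ratio of the diameter to the mean distance, have the same limit laws as for the uniform labelled tree. Neither threshold can be lowered: for $k=2$ the tree is a path, and for $d=4$ distances in the uniform spanning tree are of order $\sqrt n(\log n)^{1/6}$~\cite{Sch}.

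We allow $\sigma_L$ to be random because nothing in (\ref{eq:model}) excludes the coexistence of phases with different local statistics. The next theorem shows that this is the only possible source of randomness. A \emph{pattern} is a finite set of edges of $\Z^d$, each marked present or absent. Its \emph{frequency} is the proportion of its $n$ translates which agree with $T_L$.

\begin{theorem}\label{thm:scale}
In Theorem~\ref{thm:main}, suppose that the $\Phi_x$ are the translates of a fixed function $\Phi$.
\begin{enumerate}[(i)]
\item If, along some sequence of values of $L$, the frequency of every pattern converges in probability to a constant, then so does $\sigma_L$.
\item If $k\ge2d$ and $\beta\le\beta_0(d,\rho)$, where $\beta_0(d,\rho)>0$, then $(\sigma_L)$ may be replaced by a deterministic sequence.
\end{enumerate}
\end{theorem}

\subsection{A spectral criterion}

Given conductances $(c_e)$ on a finite connected graph, the \emph{weighted spanning tree} takes the value $t$ with probability $Z(c)^{-1}\prod_{e\in t}c_e$. We will show that $T_L$ is a weighted spanning tree for certain random conductances. These are dependent, they have no symmetry, and many of them vanish. So we need a limit theorem which asks little of the network.

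Let $P$ be an irreducible symmetric stochastic matrix on a set $V$ of size $n$, with eigenvalues $1=\theta_1>\theta_2\ge\dots\ge\theta_n\ge0$. For $p>2$, set
\[
\Mp(P)=\frac1n\sum_{i=2}^n(1-\theta_i)^{-p}.
\]
Let $T$ be the weighted spanning tree with conductances $P(x,y)$, $x\ne y$. Write $d_T$ for its graph distance and $\mu_T$ for the uniform probability measure on $V$.

\begin{theorem}\label{thm:network}
Fix $p>2$ and $B<\infty$, and let $\sigma(P)$ be defined by (\ref{eq:sigma}) below. Along any sequence of such matrices with $n\to\infty$ and $\Mp(P)\le B$,
\[
\Big(V,\frac{d_T}{\sigma(P)\sqrt n},\mu_T\Big)\convdist(\Tcal,d_\Tcal,\mu)
\]
in the Gromov--Hausdorff--Prokhorov sense. For large $n$, $\sigma(P)$ lies between two positive constants depending only on $p$ and $B$.
\end{theorem}

When there is no degree constraint, our argument does not use the lattice structure.

\begin{corollary}\label{cor:general}
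Let $G_n$ be connected graphs on $n$ vertices with uniformly bounded degrees, whose non-zero Laplacian eigenvalues satisfy $\sum_i\lambda_i^{-p}=O(n)$ for some $p>2$. Let $E_x$ be the edge set of the ball of radius $\rho$ around $x$. Then the conclusion of Theorem~\ref{thm:main} holds for the spanning tree of $G_n$ with law proportional to $\exp(-\sum_x\Phi_x(t\cap E_x))$, where $|\Phi_x|\le\beta$.
\end{corollary}

This applies, for instance, to every sequence of bounded-degree expanders.

\subsection{Discussion}

Peres and Revelle~\cite{PR} proved that the random finite-dimensional distributions of the uniform spanning tree of a high-dimensional transitive graph converge to those of $\Tcal$, and Schweinsberg~\cite{Sch} treated $\Z_L^4$. Michaeli, Nachmias and Shalev~\cite{MNS} found the order of the diameter. Gromov--Hausdorff--Prokhorov convergence is due to Archer, Nachmias and Shalev~\cite{ANS} for transitive graphs and to Archer and Shalev~\cite{AS} for dense graphs. Makowiec, Salvi and Sun~\cite{MSS} estimated the diameter for independent random conductances. In all of these works, the weight of a tree is a product over its edges. Spanning trees of bounded degree have been studied from the points of view of existence~\cite{Win}, algorithms~\cite{FR} and enumeration~\cite{Yus}. We are not aware of an earlier scaling limit for them on a lattice.

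Our mixture representation is analogous to the treatment of gradient fields as mixtures of Gaussian fields by Biskup and Koteck\'y~\cite{BK} and Biskup and Spohn~\cite{BS}; see also~\cite{BCS}. There, being a mixture is a restriction on the potential. For trees it is automatic, because each edge has only two states.

The main difficulty comes from the degree constraint. For $k=3$, the random network is itself a graph of maximum degree three, and we must show that it is $d$-dimensional. Adding a few independent edges to a connected graph is known to make it well connected (Benjamini and Tassion~\cite{BT}; Krivelevich, Reichman and Samotij~\cite{KRS}). In our setting, however, an edge can be added only after others have been removed. We make room for it by a localised version of the exchange argument of Win~\cite{Win} and F\"urer and Raghavachari~\cite{FR}. We then recover independence by replacing the spanning tree with a spanning family of linear subspaces.

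In the proof of Theorem~\ref{thm:network}, the use of killing and of blocks follows~\cite{PR}. For tightness, we add branches in dyadic stages, as in the compactness proofs for line-breaking constructions in~\cite{A1,GH}. The estimate needed at each stage comes from exchangeability and an idea of Lyons, Peres and Schramm~\cite{LPS}.

Our method does not cover weights with gaps in their support, such as degrees restricted to $\{1,3\}$. We also do not decide whether the hypothesis of Theorem~\ref{thm:scale}(i) holds for the uniform spanning tree of maximum degree three.

Throughout, $c$ and $C$ are positive constants which depend only on the fixed parameters and may change from line to line.

\section{A random network behind the tree}\label{sec:mixture}

In this section, we construct the random conductances and bound their spectral moments. We then deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:network}. We assume that $L$ is large.

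\subsection{A mixture representation}

\begin{lemma}\label{lem:mixture}
Let $F$ be a finite set. The following hold if $K_0$ is sufficiently large in terms of $|F|$, $\beta$ and $k$.
\begin{enumerate}[(i)]
\item For any $f:2^F\to[e^{-\beta},e^\beta]$ there are $q(A)>0$ such that
\[
f(S)=\sum_{A\subset F}q(A)K_0^{|S\cap A|-|S\setminus A|}\quad\text{for all }S\subset F.
\]
\item There are $q'(A)>0$ such that
\[
\Ind(|S|\le k)=\sum_{A\subset F,\,|A|\le k}q'(A)K_0^{|S|}\Ind(S\subset A)\quad\text{for all }S\subset F.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the unknowns $q(A)K_0^{|A|}$, the first linear system has matrix $(K_0^{-|A\triangle S|})_{S,A}$. This tends to the identity as $K_0\to\infty$, so for large $K_0$ the solution is uniformly close to $f$, and hence positive. In (ii), both sides vanish when $|S|>k$. The remaining equations form a square system with matrix $(K_0^{-|A\setminus S|}\Ind(S\subset A))_{S,A}$, and the same argument applies.
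\end{proof}

Apply (i) to $e^{-\Phi_x}$, obtaining weights $q_x$, and apply (ii) to the $2d$ edges at $x$. An \emph{environment} $\xi=(A_x,a_x)_{x\in V}$ consists of sets $A_x\subset E_x$ and of sets $a_x$ of at most $k$ edges incident to $x$. We call the elements of $a_x$ the \emph{ports} of $x$. Define
\[
\omega=\{xy\in E:xy\in a_x\cap a_y\},\qquad c^\circ_e=\prod_{x:\,e\in E_x}K_0^{2\Ind(e\in A_x)-1},\qquad c_e=c_e^\circ\,\Ind(e\in\omega).
\]
Then $c_e^\circ\in[1/K,K]$ for a constant $K$. Give the pair $(t,\xi)$ probability proportional to
\begin{equation}\label{eq:joint}
\prod_{x\in V}q_x(A_x)q'(a_x)\prod_{e\in t}c_e .
\end{equation}
Since $\prod_xK_0^{\deg_t(x)}=K_0^{2n-2}$ does not depend on $t$, Lemma~\ref{lem:mixture} shows that the marginal law of the tree is (\ref{eq:model}). Conditionally given $\xi$, the tree $T_L$ is the weighted spanning tree with conductances $(c_e)$. In particular, $\omega$ is a connected spanning subgraph.

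Until the end of Section~\ref{sec:spectrum}, we condition on $(A_x)$; all estimates will be uniform in its value. Thus $c^\circ$ is fixed, and the ports have law proportional to $Z(c)\prod_xq'(a_x)$.

\subsection{Local repairs and sprinkling}

We first need to know that a graph can be rewired near a given vertex without violating the degree constraint or losing any connections. We defer the proof to the Appendix.

\begin{lemma}\label{lem:repair}
There exists $R=R(d)$ with the following property. Let $Q=[-R,R]^d\cap\Z^d$ and let $(k_x)_{x\in Q}$ be non-negative integers with $k_x\ge3$ whenever $\|x\|_\infty<R$. Call a set $F$ of edges of $Q$ admissible if $\deg_F(x)\le k_x$ for all $x$. For any admissible $F$, there is an admissible $F'$ which connects every pair of vertices connected by $F$, and which connects $0$ to each of its $2d$ neighbours.
\end{lemma}

A \emph{cell} is a translate of $Q$ in the torus. It is \emph{good} if its centre is connected to each of its neighbours by a path of $\omega$ inside the cell. For $S\subset V$, let $\partial S$ be the set of edges of the torus with exactly one end in $S$, and let $\partial_\omega S=\omega\cap\partial S$. Let $\R_0^V$ be the space of vectors whose co-ordinates sum to zero.

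Fix a family of vertex-disjoint cells. By a \emph{site} we mean either one of these cells or an edge which is not contained in any of them. Each edge lies in exactly one site.

\begin{proposition}\label{prop:sprinkle}
On an extension of the probability space, there exist a $\sigma$-algebra $\mathcal G$ and $\mathcal G$-measurable subspaces $U_i\subset\R_0^V$, one for each site $i$, with the following properties.
\begin{enumerate}[(a)]
\item The vectors in $U_i$ are supported on the vertices of $i$, and $\sum_iU_i=\R_0^V$.
\item For any $S\subset V$, if $\Ind_S$ is not orthogonal to $U_i$ then $i$ contains an edge of $\partial_\omega S$.
\item Conditionally given $\mathcal G$, the cells of the family are good independently, each with probability at least $\varepsilon_0$, where $\varepsilon_0>0$ is a constant.
\end{enumerate}
\end{proposition}

\begin{proof}
For $e=xy$, let $b_e=\Ind_x-\Ind_y$. The Laplacian of the network is $\Lap=\sum_ec_eb_eb_e^\top$. Let $\Lap_Q$ be the part of this sum which comes from the edges of a cell $Q$, and let $E_Q^+$ be the set of edges of $Q$ whose ends are connected by $\omega$ inside $Q$. By the Cauchy--Schwarz inequality along a path, $b_eb_e^\top\le K|Q|\Lap_Q$ as quadratic forms, for every $e\in E_Q^+$. So with $\delta=1/(dK|Q|^2)$ we may write
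\begin{equation}\label{eq:virtual}
\Lap_Q=\delta\sum_{e\in E_Q^+}b_eb_e^\top+\sum_jz_jz_j^\top,
\end{equation}
where the $z_j$ are finitely many vectors in the range of $\Lap_Q$. We choose them as a function of the ports $a_Q=(a_x)_{x\in Q}$.

Now attach a list of vectors to each site. A good cell receives the vectors $\sqrt\delta\,b_e$ and $z_j$ from (\ref{eq:virtual}). Any other site receives $\sqrt{c_e}\,b_e$ for each of its edges $e\in\omega$. Then $\Lap$ is the sum of $vv^\top$ over all listed vectors $v$. By the matrix-tree theorem and the Cauchy--Binet formula,
\[
Z(c)=\sum_I\det(I)^2,
\]
where $I$ runs over the choices of $n-1$ entries from the lists, and $\det(I)$ is their determinant after one fixed co-ordinate has been deleted. Sample $(a,I)$ with probability proportional to $\det(I)^2\prod_xq'(a_x)$. This leaves the law of the ports unchanged, and $I$ is a basis of $\R^V_0$.

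Let $I_i$ be the part of $I$ attached to the site $i$, and let $U_i$ be its span. Property (a) is clear. If $i$ contains no edge of $\partial_\omega S$, then $\Ind_S$ is in the kernel of the part of $\Lap$ which comes from $i$. The range of that part contains $U_i$, which gives (b).

Call a port of $x\in Q$ \emph{outer} if it leads out of $Q$. Let $\mathcal G$ be generated by the subspaces $U_i$, the outer ports of the cells, and the ports of the vertices outside the cells. Changing basis within each $U_Q$, we see that $\det(I)^2$ is a $\mathcal G$-measurable multiple of $\prod_Q\Gram(I_Q)$, where $\Gram$ denotes the Gram determinant. Hence, given $\mathcal G$, the pairs $(a_Q,I_Q)$ are independent. Each has law proportional to
\[
\Gram(I_Q)\prod_{x\in Q}q'(a_x)
\]
on the set of \emph{compatible} pairs, namely those which have the given outer ports and for which $I_Q$ is a basis of $U_Q$.

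It remains to bound the probability that $Q$ is good. If $Q$ is good for every compatible pair, there is nothing to prove. Otherwise, take a compatible pair for which it is not. Then $U_Q$ is spanned by $(b_e)_{e\in f}$ for some forest $f$ of $\omega$-edges in $Q$. Apply Lemma~\ref{lem:repair} to the $\omega$-edges in $Q$, taking $k_x$ to be $k$ minus the number of outer ports of $x$. Let $a'_x$ consist of those outer ports and the edges of $F'$ at $x$. With the ports $a'_Q$ the cell is good and $f\subset E_Q^+$. So $(a_Q',(\sqrt\delta\,b_e)_{e\in f})$ is a compatible pair. Its weight is at least $(\delta\min q')^{|Q|}$, because $\Gram((b_e)_{e\in f})$ is a positive integer. On the other hand, there are only boundedly many pairs for which $Q$ is not good, and each has bounded weight. This proves (c).
\end{proof}

\subsection{Isoperimetry}

Call $S\subset V$ \emph{thin} if it is connected in the torus, $|S|\le n/2$ and
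\[
|\partial_\omega S|\le\kappa\,\frac{|\partial S|}{\log(2|S|)}.
\]
Let $W_s$ be the union of the thin sets of size at least $s$.

\begin{proposition}\label{prop:thin}
If the constant $\kappa>0$ is small enough then, for all $x\in V$ and $s\ge1$,
\[
\Prob{x\in W_s}\le C\exp(-cs^{1-1/d}).
\]
\end{proposition}

\begin{proof}
By greedy colouring, partition $V$ into at most $\chi=(4R+1)^d$ classes, in such a way that cells centred in the same class are disjoint. Fix integers $v\le n/2$ and $m$, and put $j=\lfloor\kappa m/\log(2v)\rfloor$ and $m'=\lceil m/(2d\chi)\rceil$. Consider connected sets $S\ni x$ with $|S|=v$ and $|\partial S|=m$. For each of them, some class contains at least $m'$ vertices of $S$ which have a neighbour outside $S$. We fix a class, restrict attention to the corresponding sets $S$, and apply Proposition~\ref{prop:sprinkle} to its cells.

Say that $S$ \emph{splits} the site $i$ if $\Ind_S$ is not orthogonal to $U_i$. Let $\mathcal S$ be the $\mathcal G$-measurable family of those sets $S$ which split at most $j$ sites. By (b), it contains all of the thin ones. Suppose that $S$ and $S'$ split the same sites and have the same intersection with each of them. Then $\Ind_S-\Ind_{S'}$ is orthogonal to every $U_i$, so it is constant by (a). It vanishes at $x$, and so $S=S'$. A site split by $S$ must meet $S$, and therefore comes within distance $v$ of $x$. It follows that
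\[
|\mathcal S|\le(Cv^d)^j\le e^{C\kappa m}.
\]

A good cell whose centre is in $S$ and has a neighbour outside $S$ contains an edge of $\partial_\omega S$. For small $\kappa$ we have $j\le\varepsilon_0m'/2$. So by (c) and Chernoff's bound, any given $S\in\mathcal S$ is thin with conditional probability at most $e^{-\varepsilon_0m'/8}$. Decreasing $\kappa$ and summing over the classes, we find that a thin set $S\ni x$ with $|S|=v$ and $|\partial S|=m$ exists with probability at most $\chi e^{-cm}$.

The isoperimetric inequality for the torus~\cite{BL} states that $m\ge cv^{1-1/d}$. Summing over such $m$, and then over $v\ge s$, completes the proof.
\end{proof}

\subsection{The spectrum}\label{sec:spectrum}

Let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ be the Laplacian eigenvalues of the unweighted graph $\omega$.

\begin{proposition}\label{prop:spectrum}
For $2<p<d/2$, we have $\E{\sum_{i\ge2}\lambda_i^{-p}}\le Cn$.
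\end{proposition}

\begin{proof}
Fix $D\in(2p,d)$. Let $\omega_s$ be obtained from $\omega$ by adding all edges of the torus which meet $W_s$. Take $S$ with $|S|\le n/2$, and let $S'$ be one of its connected components in the torus. If $|S'|<s$ then $|\partial_\omega S'|\ge1\ge|\partial S'|/(2ds)$, since $\omega$ is connected. If $|S'|\ge s$, then either $S'$ is not thin or $\partial S'\subset\omega_s$. Summing over components, we get
\[
|\partial_{\omega_s}S|\ge\frac{c\,|\partial S|}{s\log(2|S|)}\ge\frac cs|S|^{1-1/D}.
\]
Let $P_s$ be the chain which crosses each incident edge of $\omega_s$ with probability $1/(4d)$ and otherwise stays put. Its conductance profile thus satisfies $\phi(u)\ge cs^{-1}(nu)^{-1/D}$. Theorem 1 of Morris and Peres~\cite{MP} states that $|nP_s^t(x,y)-1|\le\epsilon$ as soon as
\[
t\ge1+\int_{4/n}^{4/\epsilon}\frac{4\,du}{u\phi(u)^2}.
\]
The integral is at most $Cs^2(n/\epsilon)^{2/D}$, and so $\tr P_s^t-1\le Cn(s^2/t)^{D/2}$ for $t\ge2$. Taking $t=\lceil2/\lambda\rceil$, we see that $\omega_s$ has at most $Cn(s^2\lambda)^{D/2}$ Laplacian eigenvalues in $(0,\lambda]$, for any $\lambda\le1$.

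The Laplacians of $\omega$ and $\omega_s$ differ by a matrix of rank at most $2d|W_s|$. Hence $\mathcal N(\lambda)=\#\{i\ge2:\lambda_i\le\lambda\}$ is at most $Cn(s^2\lambda)^{D/2}+2d|W_s|$. With $s=\lceil\log^2(2/\lambda)\rceil$, Proposition~\ref{prop:thin} yields
\[
\E{\mathcal N(\lambda)}\le Cn\lambda^{D/2}\log^{2D}(2/\lambda).
\]
The result follows, since $\sum_{i\ge2}\lambda_i^{-p}\le n+\int_0^1p\lambda^{-p-1}\mathcal N(\lambda)\,d\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $P_\xi=\mathrm{Id}-\Lap/(4dK)$. This is an irreducible symmetric stochastic matrix with non-negative eigenvalues, and $1-\theta_i\ge\lambda_i/(4dK^2)$. Take $p=9/4$. By Proposition~\ref{prop:spectrum}, the random variables $\Mp(P_\xi)$ are tight. Set $\sigma_L=\sigma(P_\xi)$.

Since Theorem~\ref{thm:network} holds along every sequence, its conclusions are uniform over matrices with $\Mp(P)\le B$. Hence $(\log\sigma_L)$ is tight, and the conditional law of $(V,d_L/(\sigma_L\sqrt n),\mu_L)$ given $\xi$ converges in probability to the law of $\Tcal$. As $\sigma_L$ is a function of $\xi$, both assertions follow. \qed

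\medskip
For Corollary~\ref{cor:general}, we use only part (i) of Lemma~\ref{lem:mixture}. The conductances then lie in $[1/K,K]$, so the eigenvalues of $\Lap$ are at least $1/K$ times those of $G_n$, and the same proof applies.

\section{Convergence of weighted spanning trees: proof of Theorem~\ref{thm:network}}\label{sec:network}

We write $\LE$ for chronological loop-erasure and $|Y|$ for the number of vertices of a path $Y$. We use Wilson's algorithm~\cite{Wil} in the following form. Given the subtree of $T$ spanned by some vertices, the path in $T$ from a further vertex to this subtree is the loop-erasure of a $P$-walk stopped on hitting it. Throughout, $x_1,x_2,\dots$ are independent uniform vertices, independent of $T$, and $T(m)$ is the subtree spanned by $x_1,\dots,x_m$. We assume that $n$ is large in terms of $p$ and $B$.

\subsection{Random walk estimates}

Let $\eta=\frac16(\frac12-\frac1p)$ and define three time-scales,
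\[
\tau=\lceil n^{1/2-5\eta}\rceil,\qquad b=\lceil n^{1/2-4\eta}\rceil,\qquad r=\lceil n^{1/2-\eta}\rceil.
\]
Since $1-\theta_2\ge(Bn)^{-1/p}$, we have
\begin{equation}\label{eq:mix}
|P^t(x,y)-1/n|\le\theta_2^t\le n^{-10}\quad\text{for }t\ge\tau.
\end{equation}
So stretches of a stationary walk which are separated by at least $\tau$ steps can be coupled with independent stationary walks, with an error probability of at most $n^{-9}$ per stretch.

Let $X$ and $X'$ be independent stationary walks. As $\theta^t\le C(t(1-\theta))^{-p}$ for $\theta\in[0,1)$, we also have
\begin{equation}\label{eq:return}
\Prob{X_0=X_t}=\frac1n\tr P^t\le\frac1n+C(1+t)^{-p}.
\end{equation}
Let $J_t=\#\{(s,s')\in[0,t)^2:X_s=X'_{s'}\}$. By the symmetry of $P$,
\[
\Prob{X_s=X'_{s'},\,X_u=X'_{u'}}=n^{-2}\tr P^{|s-u|+|s'-u'|}.
\]
Summing, and using $p>2$, we obtain
\begin{equation}\label{eq:second}
\E{J_t^2}\le\frac{t^4}{n^2}+\frac{Ct^2}n\sum_{j\ge0}(1+j)^{1-p}\le\frac{Ct^2}n\quad\text{for }t\le\sqrt n.
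\end{equation}

A time $t$ is a \emph{cut time} of a path if no vertex is visited both at a time at most $t$ and at a time greater than $t$. It is a \emph{local cut time} of $X$ if it is a cut time of $X[t-\tau,t+\tau]$.

\begin{lemma}\label{lem:cut}
Any given time is a local cut time of $X$ with probability at least $c$.
\end{lemma}

\begin{proof}
We use a last-intersection decomposition, as in Lawler~\cite{Law}. Extend $X$ to negative times, and let $e(v)$ be the probability that $0$ is a local cut time given $X_0=v$. By (\ref{eq:return}), there is a constant $s_0$ such that, with probability at least $1/2$, every $(i,j)\in[0,2\tau]^2$ with $X_{-i}=X_j$ has $i+j\le s_0$. On this event, such a pair with $i+j$ maximal satisfies $X[-i-\tau,-i]\cap X(j,j+\tau]=\varnothing$. By reversibility and the Markov property,
\[
\frac12\le\sum_{i+j\le s_0}\sum_v\Prob{X_{-i}=X_j=v}e(v)\le(s_0+1)^2\,\frac1n\sum_ve(v).\qedhere
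\]
\end{proof}

We can now define the scale factor. Let
\begin{equation}\label{eq:sigma}
Y=\LE(X[0,r)),\qquad h=\Prob{X'[0,r)\cap Y\neq\varnothing},\qquad\sigma(P)=\frac{\mathbb E|Y|}{\sqrt{nh}}.
\end{equation}

\begin{lemma}\label{lem:scale}
We have $cr\le\mathbb E|Y|\le r$ and $cr^2/n\le h\le r^2/n$. In particular, $c\le\sigma(P)\le C$.
\end{lemma}

\begin{proof}
The upper bounds are immediate. By (\ref{eq:mix}), the probability that $X[0,r)$ visits a vertex at two times more than $\tau$ apart is at most $2r^2/n=o(1)$. So by Lemma~\ref{lem:cut}, each $s<r$ is a cut time of $X[0,r)$ with probability at least $c$. Distinct cut times give distinct vertices of $Y$, whence $\mathbb E|Y|\ge cr$. Let $J^*$ count the pairs $(s,s')$ contributing to $J_r$ for which $s$ is a cut time. Then $\E{J^*}\ge cr^2/n$, and $h\ge\E{J^*}^2/\E{J_r^2}\ge cr^2/n$ by (\ref{eq:second}).
\end{proof}

\subsection{Convergence of random finite-dimensional distributions}

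\begin{proposition}\label{prop:fdd}
For each $m$, the matrix $(d_T(x_i,x_j)/(\sigma(P)\sqrt n))_{i,j\le m}$ converges in distribution to the matrix of distances between $m$ independent $\mu$-distributed points of $\Tcal$.
\end{proposition}

\begin{proof}
Let $N=\lfloor1/h\rfloor$, which is of order $n^{2\eta}$. We will compare $T$ with the uniform labelled tree on $N$ vertices, for which the statement, with scale $\sqrt N$, is Aldous' theorem~\cite{A1,A3}.

\medskip\noindent\emph{Killing.} Run Wilson's algorithm from $x_1,\dots,x_m$, starting with the empty forest, and kill each walk with probability $q$ before every step. Each walk stops when it is killed or meets the current forest. Let $F$ be the resulting forest. Killing amounts to adding one vertex to the network. The weighted spanning tree of a network, restricted to a connected subnetwork, is stochastically dominated by the weighted spanning tree of that subnetwork~\cite[Chapter 10]{LP}. So we may couple $F$ and $T$ in such a way that $F\subset T$. When $F$ is connected, it gives the same distances between the $x_i$ as $T$ does.

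Fix a small $\varepsilon>0$. Let $F'$ be the forest obtained in the same way from the $N\times N$ matrix with all entries $1/N$, using killing probability $q'=\varepsilon/\sqrt N$. It is related in the same way to the uniform labelled tree. Its walks are sequences of independent uniform \emph{letters} from $\{1,\dots,N\}$.

Let $l_t$ be the size of the loop-erasure of $t$ such letters. Then $\Prob{l_t=j}\le\Prob{l_{t-1}=j-1}+1/N$, so $\Prob{l_t=j}\le j/N$ for $t>j$. Thus the first branch of $F'$ has at most $u=\lceil\sqrt{\varepsilon N}\rceil$ vertices with probability at most $uq'+u^2/N$. If it has more, then each later walk is killed before meeting the forest with probability at most $q'N/u$. For large $n$, it follows that
\begin{equation}\label{eq:conn}
\Prob{F'\text{ is not connected}}\le Cm\sqrt\varepsilon.
\end{equation}

\medskip\noindent\emph{Blocks.} Let $M=\lceil\varepsilon^{-2}\sqrt N\rceil$. Sample each of the $m$ stationary walks for $M$ consecutive \emph{periods} of $r+2b$ times, and order the $mM$ periods walk by walk. Choose $q$ so that $(1-q)^{r+2b}=1-q'$. We may then arrange that the $j$th walk is killed in its $i$th period exactly when the $j$th sequence of letters is killed after its $i$th letter.

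Number the times within each period from $0$. The walk during the times $[b,r+b)$ of period $i$ is its \emph{core} $B_i$, and we put $Y_i=\LE(B_i)$. The times in $[2b,r)$ are called \emph{deep}. Periods $i<i'$ are \emph{in contact} if $B_i\cap B_{i'}\ne\varnothing$, and they form a \emph{hit} if $Y_i\cap B_{i'}\neq\varnothing$. Consider the following events.
\begin{enumerate}[({G}1)]
\item If a vertex is visited twice, then either the two times belong to the same walk and differ by at most $\tau$, or they are deep times in different periods.
\item No period is in contact with two others.
\item Each period $i$ contains local cut times $s_i\in[b,2b)$ and $t_i\in[r,r+b)$.
\item Each walk is killed within its $M$ periods, in a period which has no contact.
\end{enumerate}
By (\ref{eq:mix}), (G1) fails with probability $O(Mr^2/n+M^2br/n)=o(1)$. Up to an error of $o(1)$, the cores are independent. Given one core, each of the others then meets it with probability at most $r^2/n$, so (G2) fails with probability $O(M^3r^4/n^2)+o(1)=o(1)$. An interval of length $b$ contains at least $cn^\eta$ times which are $4\tau$ apart, so (G3) fails with probability $o(1)$ by Lemma~\ref{lem:cut} and (\ref{eq:mix}). Finally, (G4) fails with probability at most $me^{-1/\varepsilon}+o(1)$.

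For independent cores, the indicator that $(i,i')$ is a hit has mean $h$, and it is independent of the family of indicators involving neither $i$ nor $i'$. By the Chen--Stein bound~\cite[Theorem 2]{AGG}, the total variation distance between such an array $(I_\alpha)$ and independent Poisson variables with the same means is at most
\[
C\sum_{\alpha\cap\alpha'\ne\varnothing}\E{I_\alpha}\E{I_{\alpha'}}+C\sum_{\alpha\cap\alpha'\ne\varnothing,\ \alpha\ne\alpha'}\E{I_\alpha I_{\alpha'}}=O(M^3r^4/n^2)=o(1).
\]
The same holds for the indicators that the $i$th and $i'$th letters are equal, which have mean $1/N$. Since $M^2|h-1/N|\to0$, we may couple the two models so that, with probability $1-o(1)$,
\begin{enumerate}
\item[(G5)] periods $i<i'$ form a hit if and only if the $i$th and $i'$th letters are equal.
\end{enumerate}

\medskip\noindent\emph{Comparison of the two algorithms.} Suppose that (G1)--(G5) hold. Cut the walks immediately after the times $t_i$, and let $U_i$ be the stretch which ends at $t_i$. (In the period of killing, let it end at the killing time instead.) By (G1) and (G3), two stretches are vertex-disjoint unless their periods are in contact. For a period which is not one of killing, both $\LE(U_i)$ and $Y_i$ consist of the loop-erasure of the walk on $(s_i,t_i]$, together with at most $4b$ vertices visited at times which are not deep. Hence
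\begin{equation}\label{eq:unit}
\big||\LE(U_i)|-|Y_i|\big|\le4b,
\end{equation}
and $U_{i'}$ meets $\LE(U_i)$ if and only if $(i,i')$ is a hit.

Run the two algorithms side by side, reading one stretch for each letter. We claim that, after each reading, the forest in $V$ (including the path in progress) is obtained from the forest of letters by replacing each letter with a connected piece. The piece of a letter added at reading $i$ is $\LE(U_i)$ until that letter is erased or read again.

Indeed, consider reading $i'$. Suppose first that its letter is not currently present. By (G2), the only piece that $U_{i'}$ could meet is $\LE(U_i)$, where $i$ is in contact with $i'$. If that piece is present then $(i,i')$ is not a hit, by (G5). So both algorithms simply extend the path in progress. Suppose instead that the letter is present, having been added at reading $i$. Then $U_{i'}$ meets the piece $\LE(U_i)$ and no other. If this piece belongs to a finished branch, both walks stop. If it belongs to the path in progress, both algorithms erase everything after it. In either case the piece is replaced by a connected subset of $U_i\cup U_{i'}$, which no later stretch meets, by (G2). This proves the claim.

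In particular, $F$ is connected if and only if $F'$ is. Let $H$ be the number of hits. Apart from $O(H+1)$ letters, whose pieces have size $O(r)$, any path in $F'$ consists of $O(H+1)$ runs of letters added at consecutive readings. The corresponding path in $F$ traverses the piece $\LE(U_i)$ of each letter in these runs from end to end. Let
\[
\Delta=\max_{i_1\le i_2}\Big|\sum_{i=i_1}^{i_2}\big(|Y_i|-\mathbb E|Y|\big)\Big|,
\]
and let $x'_1,\dots,x'_m$ be the initial letters. When the forests are connected, (\ref{eq:unit}) gives
\[
\big|d_F(x_i,x_j)-\mathbb E|Y|\,d_{F'}(x'_i,x'_j)\big|\le C(H+1)(r+\Delta)+4mMb.
\]
Now $H$ is tight, and $\Delta/(r\sqrt M)$ is tight by Kolmogorov's inequality for the independent cores. So the right-hand side is $o(r\sqrt N)$ in probability. On the other hand, $\sigma(P)\sqrt n\sim\mathbb E|Y|\sqrt N\ge cr\sqrt N$. In view of (\ref{eq:conn}), the proposition follows on letting $n\to\infty$ and then $\varepsilon\to0$.
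\end{proof}

\subsection{Gromov--Hausdorff--Prokhorov convergence}

It remains to show that no vertex is far from $T(m)$. Write $H_A$ for the hitting time of a non-empty set $A$ by the stationary walk $X$. Say that $A$ is \emph{$t$-avoidable} if $\Prob{H_A>t}>1/4$.

\begin{lemma}\label{lem:avoid}
For $m\ge2$ and $1\le t\le\sqrt n$, we have $\Prob{T(m)\text{ is $t$-avoidable}}\le Cn/(mt^2)$.
\end{lemma}

\begin{proof}
Call $\{i,j\}\subset\{1,\dots,m+2\}$ a \emph{cherry} if the paths from $x_i$ and $x_j$ to the subtree spanned by the other $m$ points have a common vertex outside that subtree. Distinct cherries are disjoint. Indeed, suppose that $\{1,2\}$ and $\{1,3\}$ are cherries, and root $T$ at $x_4$. Then some ancestor of $x_1$ is an ancestor of $x_2$ but not of $x_3$, and another is an ancestor of $x_3$ but not of $x_2$, which is impossible. So there are at most $(m+2)/2$ cherries and, by exchangeability,
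\begin{equation}\label{eq:cherry}
\Prob{\{m+1,m+2\}\text{ is a cherry}}\le\frac1{m+1}.
\end{equation}

Now condition on $T(m)$, and suppose that its vertex set $A$ is $t$-avoidable. Generate the next two branches using $X$ and $X'$, and let $H_A'$ be the hitting time of $A$ by $X'$. We obtain a cherry if $X'[0,H'_A)$ meets $\LE(X[0,H_A])$. Let $J$ count the pairs $(s,s')\in[0,t)^2$ with $X_s=X'_{s'}$, $s<H_A$ and $s'<H_A'$. By the Cauchy--Schwarz inequality,
\[
\E J=\sum_v\Big(\sum_{s<t}\Prob{X_s=v,\,s<H_A}\Big)^2\ge\frac1n\Big(\frac t4\Big)^2.
\]

We now argue as in~\cite{LPS}. For such a pair, let $\gamma=\LE(X[0,s])$. Let $i$ be the first index along $\gamma$ of a vertex visited by $X[s,H_A)$, and define $i'$ in the same way using $X'[s',H_A')$. Given the two pasts, the two futures are independent and identically distributed, so $i'\le i$ with conditional probability at least $1/2$. When this happens, $\gamma_{i'}$ is never erased and we have a cherry. The number of pairs for which it happens has mean at least $t^2/(32n)$ and is at most $J_t$. By (\ref{eq:second}), it is positive with probability at least $ct^2/n$. Comparison with (\ref{eq:cherry}) proves the lemma.
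\end{proof}

\begin{proposition}\label{prop:tight}
For every $\delta>0$,
\[
\lim_{m\to\infty}\limsup_{n\to\infty}\Prob{\max_{x\in V}d_T(x,T(m))>\delta\sqrt n}=0.
\]
\end{proposition}

\begin{proof}
Suppose that $t\ge\tau$ and that $A$ is not $t$-avoidable. By (\ref{eq:mix}), a walk from any vertex hits $A$ within $2t$ steps with probability at least $1/2$. A loop-erasure is no longer than the walk itself. So, on the event that $T(m)$ is not $t$-avoidable,
\begin{equation}\label{eq:branch}
\Prob{d_T(x,T(m))>2lt\mid T(m)}\le2^{-l}\quad\text{for all }x\in V\text{ and integers }l\ge1.
\end{equation}
Let $j_*=\lfloor4\eta\log_2n\rfloor$ and $t_j=\lfloor2^{-j/4}\sqrt n\rfloor$, so that $t_j\ge\tau$ for $j\le j_*$. By Lemma~\ref{lem:avoid}, $T(2^j)$ is $t_j$-avoidable with probability at most $C2^{-j/2}$. For $j<j_*$, apply (\ref{eq:branch}) with $l=2j$ to each of the next $2^j$ sampled vertices. This shows that $T(2^{j+1})$ lies within distance $4jt_j$ of $T(2^j)$, except with probability $C2^{-j/2}$. For $j=j_*$, apply it with $l=\lceil2\log_2n\rceil$ to all $n$ vertices. Hence, except with probability $C2^{-j_0/2}+o(1)$,
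\[
\max_xd_T(x,T(2^{j_0}))\le\sum_{j\ge j_0}4jt_j+Ct_{j_*}\log n\le\big(Cj_02^{-j_0/4}+o(1)\big)\sqrt n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
The bounds on $\sigma(P)$ are in Lemma~\ref{lem:scale}. Divide all distances by $\sigma(P)\sqrt n$, and equip $T(m)$ with the empirical measure of $x_1,\dots,x_m$. By Proposition~\ref{prop:fdd}, this space converges in distribution to the corresponding subtree of $\Tcal$, which in turn converges almost surely to $\Tcal$ as $m\to\infty$. It thus suffices to show that $T(m)$ is close to $T$ in probability, as $n\to\infty$ and then $m\to\infty$.

For the Hausdorff distance, this is Proposition~\ref{prop:tight}. That proposition, together with the tightness of the total length of $T(m)$ for fixed $m$, also shows the following. For each $\delta>0$ and large $n$, with probability at least $1-\delta$, the tree $T$ has a partition into at most $C(\delta)$ sets of diameter at most $\delta$. Choose such a partition as a function of $T$. Given $T$, the empirical and uniform masses of each part differ by at most $m^{-1/2}$ in expectation. This gives the required bound on the Prokhorov distance.
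\end{proof}

\section{The scale factor}

In this section, we prove Theorem~\ref{thm:scale}. The main step is to show that $\sigma(P_\xi)$ depends only on the local statistics of the environment. Frequencies of patterns in $\xi$ are defined as for the tree.

\begin{proposition}\label{prop:local}
Let $\xi_L$ be deterministic environments such that $\Mp(P_{\xi_L})\le B$. Suppose that their pattern frequencies converge to the probabilities given by a translation-invariant law $\nu$ on environments in $\Z^d$. Then $\sigma(P_{\xi_L})$ converges to a limit which depends only on $\nu$.
\end{proposition}

\begin{proof}
Call a time $s$ \emph{retained} if it is the last visit of the walk to a vertex of its loop-erasure. Decompose the event which defines $h$ according to the last time at which $X'$ is in $Y$. This gives $\sigma(P)=\ell/\sqrt\gamma$, where
\[
\ell=\frac1r\sum_{s<r}\Prob{s\text{ is retained}},\qquad\gamma=\frac1{r^2}\sum_{s,s'<r}\Prob{s\text{ is retained},\ X''[1,s']\cap Y=\varnothing}
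\]
and $X''$ is a fresh walk started from $X_s$.

Now sample $\xi$ from $\nu$. Let $X$ be a two-sided walk and $X''$ a further one-sided walk in this environment, both started from the origin. Since the transition matrix is symmetric, the environment seen from $X_t$, together with the next step, forms a stationary process. Passing to the limit in (\ref{eq:return}) gives $\Prob{X_0=X_t}\le C(1+t)^{-p}$. So there are almost surely only finitely many pairs $i,j\ge0$ with $X_{-i}=X_j$. The decomposition in Lemma~\ref{lem:cut} then shows that the component of the origin contains a vertex $v$ such that the walk started from $v$ has a cut time at $0$ with positive probability.

The event that $X$ has no cut time is shift-invariant. Up to null sets, it is therefore determined by $\xi$ and the future of $X$, and also by $\xi$ and the past. Past and future are independent given $\xi$, so its indicator is almost surely a function of $\xi$. This function is unchanged when we move the origin along the walk, and it vanishes at $v$. Hence $X$ has a cut time almost surely and, by stationarity, the cut times are unbounded in both directions. We may thus define $\LE(X)$ by erasing loops between successive cut times. We claim that
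\[
\ell\to\Prob{0\text{ is retained}},\qquad\gamma\to\Prob{0\text{ is retained},\ X''[1,\infty)\cap\LE(X)=\varnothing}.
\]

On the torus, shift time so that $s=0$. For $R_1<R_2<R_3$, consider the following events, both on the torus and in $\Z^d$:
\begin{enumerate}[(a)]
\item $X_i=X''_j$ only if $|i|\le R_1$ and $j\le R_1$;
\item $X[-R_3,R_3]$ has cut times in both $[-R_2,-R_1)$ and $[R_1,R_2]$;
\item every cut time of $X[-R_3,R_3]$ in $[-R_2,R_2]$ is a cut time of the whole walk.
\end{enumerate}
When these hold, the events appearing in $\ell$ and $\gamma$ are decided by a fixed rule applied to $X[-R_3,R_3]$ and $X''[0,R_1]$. The joint law of these two paths converges as $L\to\infty$. By (\ref{eq:return}), (a) fails with probability at most $CR_1^{2-p}+o(1)$, and (c) fails with probability at most $CR_2(R_3-R_2)^{2-p}+o(1)$. By the previous paragraph, the limiting probability that (b) fails tends to $0$ as $R_2\to\infty$, uniformly in $R_3$. Values of $s$ and $s'$ within $R_3$ of the ends of their ranges contribute $o(1)$. Choosing $R_1$, $R_2$ and $R_3$ large in turn proves the claim. The limit of $\gamma$ is positive by Lemma~\ref{lem:scale}.
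\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
(i) By (\ref{eq:joint}), the pairs $(A_x,a_x)$ are independent given $T_L$, and the law of each is a fixed function of the configuration $T_L\cap E_x$. So the frequency of a pattern in $\xi$ has conditional variance $O(1/n)$, and its conditional mean is a fixed linear combination of frequencies in $T_L$. It therefore converges in probability to a constant. Since $\Mp(P_\xi)$ is tight, Proposition~\ref{prop:local} gives the result.

(ii) We show that the number $f$ of occurrences of any given pattern in $T_L$ has variance $O(n)$. Every subsequence then has a further subsequence to which (i) applies, and so $\sigma_L$ may be replaced by its median.

For this we use a second, continuous mixture. Each edge lies in the same number $m$ of the sets $E_x$. Let $\pi$ be the probability measure on $[-1,1]^{E_0}$ with density proportional to $e^{-m|\varphi|^2}$, and let $z=\int e^{\varphi_e}d\pi$. The functions $u_S(\varphi)=\exp(\sum_{e\in S}\varphi_e)$, $S\subset E_0$, are linearly independent. So their span in $L^2(\pi)$ has a dual basis $(u_S^*)$. Set
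\[
g=1+\sum_Sz^{|S|}(e^{-\Phi(S)}-1)u_S^*,\quad\text{so that}\quad\int gu_S\,d\pi=z^{|S|}e^{-\Phi(S)}.
\]
If $\beta$ is small then $g$ is positive and the Hessian of $\log g$ has norm at most $1/2$. Since $\sum_x|t\cap E_x|=m(n-1)$ for every spanning tree $t$, we see that $T_L$ is a mixture of weighted spanning trees with conductances $e^{\psi_e}$. Here $\psi_e=\sum_{x:\,e\in E_x}\varphi_{x,e}$, and $\varphi=(\varphi_x)_{x\in V}$ has density proportional to
\[
Z(e^\psi)\prod_xg(\varphi_x)e^{-m|\varphi_x|^2}.
\]

The Hessian of $\log Z(e^\psi)$ in $\psi$ is the covariance matrix $\Gamma$ of the edge indicators of the weighted spanning tree. Its rows sum to zero, and its off-diagonal entries are non-positive~\cite[Chapter 4]{LP}, so $\|\Gamma\|\le1/2$. Hence the logarithm of the density of $\varphi$ has Hessian at most $(m/2+1/2-2m)\,\mathrm{Id}\le-m\,\mathrm{Id}$. The Brascamp--Lieb inequality~\cite{BrL} then gives $\Var(G)\le m^{-1}\mathbb E|\nabla_\varphi G|^2$ for smooth $G$. For $G=\E{f\mid\varphi}$, we have
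\[
m^{-1}|\nabla_\varphi G|^2=\sum_e\Cov(f,\Ind(e\in T_L)\mid\varphi)^2\le\|\Gamma\|\Var(f\mid\varphi).
\]
Thus $\Var(f)\le2\,\E{\Var(f\mid\varphi)}$. Finally, Pemantle and Peres~\cite{PP} show that a $1$-Lipschitz function of the edge indicators of a weighted spanning tree deviates from its mean by $a$ or more with probability at most $2e^{-a^2/(8n)}$. As $f$ has a bounded Lipschitz constant, $\Var(f\mid\varphi)\le Cn$.
\end{proof}

\appendix
\section{Appendix: proof of Lemma~\ref{lem:repair}}

Among the admissible edge sets which connect every pair connected by the given one, choose one with the fewest components. Deleting edges if necessary, we may assume that it is a forest, and we now denote it by $F$. We will show that it connects $0$ to its neighbours. Call $x$ \emph{saturated} if its degree is $k_x$.

Say that $W\subset Q$ is \emph{blocking} if all of its vertices are saturated in $F$ and the following holds. For every component $C$ of $F-W$ and every $y\in C$, the edges of $F$ within $C$ can be replaced by a spanning tree of $C$, made of lattice edges, in such a way that the result is admissible and $y$ is not saturated. We call this \emph{freeing} $y$. The set of all saturated vertices is blocking. Let $W$ be a minimal blocking set.

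We claim that no edge $yz$ of $Q$ joins two distinct components of $F-W$. Suppose otherwise. Free $y$ and $z$, each within its own component, and add the edge $yz$. The result $F^+$ is admissible and retains all of the connections of $F$. By the choice of $F$, the vertices $y$ and $z$ must already be joined by a path in $F$. Let $W'$ be the non-empty set of vertices of $W$ on this path.

On replacing $W$ with $W\setminus W'$, the set $W'$ and the components adjacent to it in $F$ merge into a single component $C'$, and the other components are unchanged. A vertex of $C'\setminus W'$ can be freed as before. The unique cycle of $F^+$ lies in $C'$ and passes through every $w\in W'$, because freeing does not alter the edges incident to $W$. So we can free $w$ by deleting from $F^+$ an edge of this cycle at $w$. Thus $W\setminus W'$ is blocking, which contradicts minimality and proves the claim.

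We now show that $W$ would have to grow exponentially away from the origin. Let $W^r=W\cap[-r,r]^d$ and $w_r=|W^r|$. Fix $1\le r\le R-2$. Let $e\le w_r$ be the number of edges of $F$ within $W^r$, and let $N$ be the number of components of $F-W$ which are joined to $W^r$ by an edge of $F$. Contract each component of $F-W$ to a point. In the resulting forest, at least $3w_r-e$ edges meet $W^r$, and these edges cover at most $w_{r+1}+N$ vertices. Hence
\begin{equation}\label{eq:forest}
3w_r-e\le w_{r+1}+N.
\end{equation}

Let $C$ be one of these $N$ components, and let $y\in C$ be adjacent to $w\in W^r$. There are $2d$ edge-disjoint lattice paths from $y$ to $w$ within $\ell^\infty$-distance $2$ of $w$. They are the edge itself, $2d-2$ paths of length three, and one path of length nine which leaves each end in the direction opposite to the other end. By the claim, each of them leaves $C$ through an edge into $W^{r+2}$. At most $2dw_{r+2}-2e$ lattice edges join $W^{r+2}$ to $Q\setminus W$, and so $N\le w_{r+2}-e/d$. Substituting into (\ref{eq:forest}), we obtain
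\[
2w_{r+2}\ge3w_r-\Big(1-\frac1d\Big)e\ge\Big(2+\frac1d\Big)w_r.
\]
Choose an odd $R$ such that $(1+\frac1{2d})^{(R-1)/2}>(2R+1)^d$. Then $w_1=0$. So $0$ and its neighbours lie outside $W$ and, by the claim, they belong to the same component of $F$. \qed

\end{document}
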